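\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Berg}{Berg}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calB}{{\mathcal B}}
\renewcommand{\theenumi}{\alph{enumi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Complete fans with only trivial tropical vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct in every dimension $n\geq 3$ a complete fan on which all tropical toric vector bundles, of any rank and over any matroid, are trivial up to matroid extensions. The existence of non-trivial bundles on complete fans was studied in \cite{P09} for toric vector bundles and in \cite{C26} by means of matroids; the obstructions found there concern bundles of rank at most $n+1$. We first define a metric on the Bergman fan of an arbitrary matroid that has non-positive curvature along all apartments. We then use it to prove a triviality criterion for bundles with trivial second Chern character. In the last section we apply this criterion to explicit fans obtained from a twisted hexagonal prism.
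\end{abstract}

\maketitle

\section{Bergman fans} \label{sec-bergman}

The purpose of this section is to measure distances in the Bergman fan of a matroid, using nothing but its rank function.

\begin{notation}
All matroids are finite and loopless. Let $M$ be a matroid of rank $r$ on the set $E$, with rank function $\rk$ and closure operator $\cl$. For $F,G\subseteq E$ we put $\rk(F|G):=\rk(F\cup G)-\rk(G)$. By submodularity this number can only decrease when $G$ grows. Hence for all $F,G,H\subseteq E$
\begin{equation} \label{eq-chain}
\rk(F|H)\leq \rk(F|G\cup H)+\rk(G|H)\leq \rk(F|G)+\rk(G|H).
\end{equation}
Bases $\calB=(b_1,\ldots,b_r)$ are always indexed by $[r]:=\{1,\ldots,r\}$, and for $S\subseteq[r]$ we write $b_S:=\{b_k \mid k\in S\}$. For a real vector $w$ with any index set and $t\in\RR$ we write $w_{\geq t}:=\{e \mid w_e\geq t\}$. The standard scalar product and norm on $\RR^r$ are denoted by $a\cdot a'$ and $|a|$.
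\end{notation}

\begin{definition}[Bergman fans and apartments]
The \emph{Bergman fan} of $M$ is the set
$$\Berg(M):=\{w\in\RR^E \mid w_{\geq t}\text{ is a flat for all }t\in\RR\}.$$
For a basis $\calB$ and $a\in\RR^r$ let $\varphi_\calB(a)\in\Berg(M)$ be the point with
$$\varphi_\calB(a)_{\geq t}=\cl\{b_k \mid a_k\geq t\}\quad\text{for all }t.$$
The image of $\varphi_\calB$ is the \emph{apartment} of $\calB$ (cf.\ \cite{KM24}). Every apartment contains the origin $0=\varphi_\calB(0)$.
\end{definition}

In a building one measures the distance between two points in an apartment containing both. Two points of a Bergman fan need not lie in a common apartment, even after enlarging the matroid (see \cite{KM24}). We therefore give a direct formula:

\begin{definition}[Distance] \label{def-distance}
For $v,w\in\Berg(M)$ we define $d(v,w)\geq 0$ by
$$d(v,w)^2:=2\iint_{s>t}\Big(\rk(v_{\geq s}|w_{\geq t})+\rk(w_{\geq s}|v_{\geq t})\Big)\,ds\,dt.$$
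The integrand is a step function with bounded support in the half-plane $s>t$. Moreover, we put
$$\langle v,w\rangle:=\tfrac12\big(d(0,v)^2+d(0,w)^2-d(v,w)^2\big).$$
\end{definition}

\begin{example} \label{ex-apartment}
Let $v=\varphi_\calB(a)$ and $w=\varphi_\calB(a')$. Then $\rk(v_{\geq s}|w_{\geq t})=|a_{\geq s}\setminus a'_{\geq t}|$. The index $k$ is counted by this number on the triangle $a'_k<t<s\leq a_k$, whose area is $\frac12\max\{a_k-a_k',0\}^2$. Thus
$$d(v,w)^2=2\iint_{s>t}\Big(|a_{\geq s}\setminus a'_{\geq t}|+|a'_{\geq s}\setminus a_{\geq t}|\Big)\,ds\,dt=|a-a'|^2.$$
\end{example}

\begin{lemma} \label{lemma-metric}
The function $d$ is a metric on $\Berg(M)$.
\end{lemma}
\begin{proof}
Symmetry is clear. Let $v\neq w$, say $v_e>w_e$. For $w_e<t<s<v_e$ the element $e$ lies in $v_{\geq s}$ but not in the flat $w_{\geq t}$. Hence $\rk(v_{\geq s}|w_{\geq t})\geq 1$ there, and $d(v,w)>0$.

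Now let $u,v,w\in\Berg(M)$ and $0<\theta<1$. For $s>t$ put $m:=(1-\theta)s+\theta t$. By \eqref{eq-chain} we have
$$\rk(u_{\geq s}|w_{\geq t})\leq\rk(u_{\geq s}|v_{\geq m})+\rk(v_{\geq m}|w_{\geq t}).$$
The linear maps $(s,t)\mapsto(s,m)$ and $(s,t)\mapsto(m,t)$ map our half-plane onto itself and have determinants $\theta$ and $1-\theta$. Integration therefore gives
$$\iint_{s>t}\rk(u_{\geq s}|w_{\geq t})\leq\frac1\theta\iint_{s>t}\rk(u_{\geq s}|v_{\geq t})+\frac1{1-\theta}\iint_{s>t}\rk(v_{\geq s}|w_{\geq t}).$$
We add the same inequality with $(u,w,\theta)$ replaced by $(w,u,1-\theta)$ and obtain
$$d(u,w)^2\leq\frac{d(u,v)^2}{\theta}+\frac{d(v,w)^2}{1-\theta}.$$
The infimum of the right hand side over $\theta$ is $(d(u,v)+d(v,w))^2$.
\end{proof}

To understand distances from points of an apartment we fold the whole Bergman fan onto that apartment:

\begin{definition}[Retractions] \label{def-retraction}
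Let $\calB$ be a basis and let $\prec$ be a total order on $[r]$. For $G\subseteq E$ we put
$$L(G):=\big\{k\in[r] \;\big|\; b_k\in\cl(G\cup\{b_l \mid l\prec k\})\big\}.$$
This set depends only on $\cl(G)$ and grows with $G$, and we have $L(\emptyset)=\emptyset$ and $L(E)=[r]$. Hence there is a unique map $\rho:\Berg(M)\rightarrow\RR^r$ with
$$\rho(w)_{\geq t}=L(w_{\geq t})\quad\text{for all }t.$$
We call it the \emph{retraction} given by $\calB$ and $\prec$. A vector $a\in\RR^r$ is \emph{decreasing} for $\prec$ if $k\prec l$ implies $a_k\geq a_l$.
\end{definition}

\begin{lemma} \label{lemma-leading}
In the situation of definition \ref{def-retraction} the following holds:
\begin{enumerate}
\item $|L(G)|=\rk(G)$ for all $G\subseteq E$, and $L(b_S)=S$ for all $S\subseteq[r]$,
\item $\rk(G_1\cup\ldots\cup G_p)\geq|L(G_1)\cup\ldots\cup L(G_p)|$ for all $G_1,\ldots,G_p\subseteq E$,
\item $\rk(b_S\cup G)=|S\cup L(G)|$ if $S$ is an initial segment for $\prec$.
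\end{enumerate}
\end{lemma}
\begin{proof}
Add the elements $b_k$ to $G$ in the order $\prec$. The rank increases exactly at the steps $k\notin L(G)$. Hence $\rk(b_S\cup G)=\rk(G)+|S\setminus L(G)|$ for every initial segment $S$. The case $S=[r]$ gives $|L(G)|=\rk(G)$, and then (c) follows. The set $L(b_S)$ contains $S$ and has the same size, which completes (a). Finally, (b) follows from (a) because $L(G_1\cup\ldots\cup G_p)$ contains every $L(G_j)$.
\end{proof}

\begin{theorem} \label{thm-retraction}
Let $\rho$ be the retraction given by $\calB$ and $\prec$, and let $v,w\in\Berg(M)$ and $a\in\RR^r$. Then
\begin{enumerate}
\item $|\rho(v)-\rho(w)|\leq d(v,w)$ and $|\rho(w)|=d(0,w)$,
\item $\langle\varphi_\calB(a),w\rangle\leq a\cdot\rho(w)$, with equality if $a$ is decreasing for $\prec$.
\end{enumerate}
In particular, the function $a\mapsto\langle\varphi_\calB(a),w\rangle$ is the minimum of finitely many linear forms.
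\end{theorem}
\begin{proof}
By lemma \ref{lemma-leading} we have
$$\rk(F|G)\geq|L(F)\setminus L(G)|\quad\text{and}\quad\rk(G|F)\geq|L(G)\setminus L(F)|,$$
with equality in both if $F=\cl(b_S)$ for an initial segment $S$. Comparing the integrals in definition \ref{def-distance} and example \ref{ex-apartment} we get $d(v,w)\geq|\rho(v)-\rho(w)|$, with equality if $v=\varphi_\calB(a)$ for a decreasing vector $a$. Moreover, $\rho(\varphi_\calB(a))=a$ for all $a$. The vector $a=0$ is decreasing, so (a) holds. It follows that
$$2\langle\varphi_\calB(a),w\rangle\leq|a|^2+|\rho(w)|^2-|a-\rho(w)|^2=2\,a\cdot\rho(w),$$
with equality for decreasing $a$. For the last statement note that every vector is decreasing for some order.
\end{proof}

\begin{remark}
Theorem \ref{thm-retraction} implies that $a\mapsto d(\varphi_\calB(a),w)^2-|a|^2$ is convex. This is the Bruhat--Tits inequality of non-positive curvature for segments in an apartment, and deducing it from retractions is the method used for buildings in \cite{BT72}. The sets $L(G)$ describe the Jordan--H\"older permutation of two flags, which was studied as a combinatorial distance in semimodular lattices in \cite{A91}.
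\end{remark}

\section{Tropical toric vector bundles} \label{sec-bundles}

In this section we recall the bundles introduced in \cite{KM24} and, in a closely related form, in \cite{KhM26}, and we prove a criterion for their triviality. Throughout, $\Sigma$ is a complete fan of strongly convex rational polyhedral cones in $\RR^n$.

\begin{definition}[Tropical vector bundles] \label{def-bundle}
A \emph{tropical (toric) vector bundle} of rank $r$ on $\Sigma$ is a pair $(M,\Phi)$, where $M$ is a matroid of rank $r$ and $\Phi:\RR^n\rightarrow\Berg(M)$ is a map with the following property: for every maximal cone $\sigma\in\Sigma$ there are a basis $\calB$ and integral linear forms $u=(u_1,\ldots,u_r)$ such that $\Phi=\varphi_\calB\circ u$ on $\sigma$.

The $u_k$ are the \emph{Chern roots} on $\sigma$. Their elementary symmetric polynomials glue to piecewise polynomial functions $c_1,\ldots,c_r$, the \emph{Chern classes} of the bundle.
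\end{definition}

\begin{example}
Let $f=(f_1,\ldots,f_r)$ be functions on $\RR^n$ that are integral linear on each cone of $\Sigma$. The Bergman fan of the free matroid on $[r]$ is $\RR^r$, so $f$ is a tropical vector bundle with this matroid. We denote it by $\calO(f_1)\oplus\ldots\oplus\calO(f_r)$.
\end{example}

The matroid of a classical toric vector bundle depends on the choice of a spanning set in a fibre. For this reason it is proposed in \cite{KM24} to regard tropical bundles up to extensions of the matroid:

\begin{definition}[Equivalent and trivial bundles] \label{def-trivial}
Let $(M,\Phi)$ be a tropical vector bundle and let $M'$ be a matroid of the same rank that has $M$ as a restriction. The \emph{extension} of $(M,\Phi)$ to $M'$ is the bundle $(M',\Phi')$ with $\Phi'(x)_{\geq t}=\cl_{M'}(\Phi(x)_{\geq t})$. \emph{Equivalence} of bundles is the equivalence relation generated by extensions and by isomorphisms of matroids. A bundle is \emph{trivial} if it is equivalent to $\calO(u_1)\oplus\ldots\oplus\calO(u_r)$ for some linear forms $u_1,\ldots,u_r$.
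\end{definition}

\begin{remark} \label{remark-invariants}
Equivalent bundles have the same Chern roots on every maximal cone. They also have the same numbers
$$\rk\big(\Phi(x_1)_{\geq t_1}\cup\ldots\cup\Phi(x_p)_{\geq t_p}\big)$$
for all $p$, all $x_j\in\RR^n$ and all $t_j\in\RR$, since extensions preserve these data.
\end{remark}

We can recognize sums of line bundles by ranks of a similar kind:

\begin{lemma} \label{lemma-splitting}
Let $f=(f_1,\ldots,f_r)$ be integral linear on each cone of $\Sigma$. Let $(M,\Phi)$ be a bundle such that on every maximal cone $\sigma$ we have $\Phi=\varphi_{\calB_\sigma}\circ f$ for a basis $\calB_\sigma=(b_{\sigma,1},\ldots,b_{\sigma,r})$. Put
$$T_{\sigma,k}:=\{l\in[r] \mid f_l\geq f_k\text{ on }\sigma\}\quad\text{and}\quad H_{\sigma,k}:=\{b_{\sigma,l} \mid l\in T_{\sigma,k}\}.$$
Assume that for every set $J$ of pairs $(\sigma,k)$
\begin{equation} \label{eq-ranks}
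\rk\Big(\bigcup_{j\in J}H_j\Big)=\Big|\bigcup_{j\in J}T_j\Big|.
\end{equation}
Then $(M,\Phi)$ is equivalent to $\calO(f_1)\oplus\ldots\oplus\calO(f_r)$.
\end{lemma}
\begin{proof}
Given a non-empty subset $H$ of a matroid, one can add a new element $e$ freely to $\cl(H)$. This is the principal extension, with rank function
$$\rk(X\cup\{e\})=\min\{\rk(X)+1,\rk(X\cup H)\}$$
for subsets $X$ of the old ground set (see \cite[section 7.2]{Ox11}). Let $M_1$ arise from $M$ by successively adding an element $e_j$ in this way for each of the sets $H_j$, and let $M_2$ be the restriction of $M_1$ to the new elements. By induction and \eqref{eq-ranks},
$$\rk\{e_j \mid j\in J\}=\min_{I\subseteq J}\Big(\Big|\bigcup_{j\in I}T_j\Big|+|J\setminus I|\Big).$$
So $M_2$ depends only on $\Sigma$ and $f$. Since $k\in T_{\sigma,k}$, the formula also shows that $\calB'_\sigma:=(e_{\sigma,1},\ldots,e_{\sigma,r})$ is a basis of both $M_1$ and $M_2$.

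Let $(M_1,\Phi_1)$ be the extension of $(M,\Phi)$ and let $x\in\sigma$. If $f_k(x)\geq t$, then $H_{\sigma,k}\subseteq\Phi(x)_{\geq t}$ and hence $e_{\sigma,k}\in\Phi_1(x)_{\geq t}$. These elements $e_{\sigma,k}$ are independent and their number is the rank of $\Phi_1(x)_{\geq t}$, so they span this flat. Thus $\Phi_1=\varphi_{\calB'_\sigma}\circ f$ on $\sigma$. Keeping only the coordinates indexed by the $e_j$ we obtain a bundle $(M_2,\Phi_2)$. It is given by the same formula, and its extension to $M_1$ is $\Phi_1$.

Hence $(M,\Phi)$ is equivalent to a bundle $(M_2,\Phi_2)$ that depends only on $\Sigma$ and $f$. As $\calO(f_1)\oplus\ldots\oplus\calO(f_r)$ satisfies the assumptions of the lemma as well, it is equivalent to the same bundle.
\end{proof}

\begin{remark}
Without extensions the existence problem has an uninteresting answer. Let the components of $f$ be the zero form and, for each maximal cone $\sigma$, a non-zero integral linear form that is non-negative on $\sigma$. In the proof above, the coordinate of $\Phi_2$ indexed by $e_j$ is $\min\{f_l \mid l\in T_j\}$. None of these coordinates vanishes identically, so $\Phi_2$ is not of the form $\varphi_\calB\circ f$ for a single basis $\calB$. Thus on every complete fan of positive dimension some trivial bundles fail the stricter condition used in \cite{C26}, which asks for such a basis in the given matroid.
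\end{remark}

By \cite{KM24} there is a bundle on the fan of $\PP^1$ that does not split in any single extension. With definition \ref{def-trivial} the analogue of Grothendieck's splitting theorem is nevertheless true:

\begin{corollary}
Every tropical vector bundle on the complete fan in $\RR$ is equivalent to a sum of line bundles.
\end{corollary}
\begin{proof}
Write $\Phi(1)=\varphi_\calB(a)$, choose an order for which $a$ is decreasing, and define $f$ by $f(1):=a$ and $f(-1):=\rho(\Phi(-1))$. By lemma \ref{lemma-leading} (a) the entries of $f(-1)$ are the values at $-1$ of the Chern roots on the negative ray. So we can number the basis on this ray as required in lemma \ref{lemma-splitting}. On each of the two rays the sets $H_{\sigma,k}$ form a chain and span flats of the form $\Phi(\pm1)_{\geq t}$. Hence \eqref{eq-ranks} follows from lemma \ref{lemma-leading} (c).
\end{proof}

The link between Chern classes and the metric of section \ref{sec-bergman} is the function
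$$q:=c_1^2-2c_2.$$
On a maximal cone it is the sum of the squares of the Chern roots. By example \ref{ex-apartment} we therefore have $q(x)=d(0,\Phi(x))^2$.

\begin{definition}[Defect]
We say that $(M,\Phi)$ has \emph{trivial second Chern character} if $q$ is a quadratic form on $\RR^n$. In this case let $g$ be the symmetric bilinear form with $g(x,x)=q(x)$. The \emph{defect} of the bundle is the symmetric function
$$\beta(x,y):=\langle\Phi(x),\Phi(y)\rangle-g(x,y)=\tfrac12\big(q(x-y)-d(\Phi(x),\Phi(y))^2\big).$$
\end{definition}

\begin{lemma}[Properties of the defect] \label{lemma-defect}
Let $(M,\Phi)$ have trivial second Chern character and let $x,x',y\in\RR^n$.
\begin{enumerate}
\item We have $\beta(x,y)\geq0$.
\item We have $\beta(tx,y)=t\beta(x,y)$ for $t\geq0$. If $x$ and $x'$ lie in a common cone of $\Sigma$, then $\beta(x+x',y)\geq\beta(x,y)+\beta(x',y)$.
\item We have $\beta(x+y,y)\leq\beta(x,y)$.
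\item If $\beta(x,-x)=0$, then $\beta(x,y)=0$.
\item Let $\sigma$ be a convex cone contained in a cone of $\Sigma$. If $\beta(\,\cdot\,,y)$ vanishes at a relative interior point of $\sigma$, then it vanishes on all of $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a): If $u$ are the Chern roots on a maximal cone, then $q=|u|^2$ holds on this cone and hence on $\RR^n$. So the images under $\Phi$ of two points $z,z'$ of this cone have distance $\sqrt{q(z-z')}$. As $\Sigma$ is complete, we can cut the segment from $x$ to $y$ into finitely many pieces, each contained in a maximal cone. Lemma \ref{lemma-metric} now gives $d(\Phi(x),\Phi(y))\leq\sqrt{q(x-y)}$.

(b): By theorem \ref{thm-retraction} the function $\beta(\,\cdot\,,y)$ is a minimum of linear forms on each cone.

(c) and (d): The triangle inequality implies
$$d(\Phi(x),\Phi(x'))^2\leq2\,d(\Phi(x),\Phi(z))^2+2\,d(\Phi(z),\Phi(x'))^2$$
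for all $x,x',z$. By the parallelogram law for $q$ this can be rewritten as
\begin{equation} \label{eq-parallelogram}
4\beta(x,z)+4\beta(x',z)\leq2\beta(x,x')+q(x+x'-2z).
\end{equation}
For $x'=y$ and $z=\frac12(x+y)$ we get $\beta(x,x+y)+\beta(y,x+y)\leq\beta(x,y)$, and (c) follows from (a). If $\beta(x,-x)=0$, we take $x'=-x$ and $z=ty$ with $t>0$ in \eqref{eq-parallelogram} and get
$$0\leq\beta(x,y)\leq\beta(x,y)+\beta(-x,y)\leq t\,q(y).$$
Letting $t$ tend to $0$ proves (d).

(e): If $x$ is the given point and $x'\in\sigma$, then $x-\varepsilon x'\in\sigma$ for some $\varepsilon>0$. By (a) and (b) we obtain $0\leq\varepsilon\beta(x',y)\leq\beta(x,y)=0$.
\end{proof}

The main result of this section says that it suffices to compute the defect on a single line:

\begin{theorem}[Triviality criterion] \label{thm-criterion}
Let $(M,\Phi)$ have trivial second Chern character. If $\beta(p,-p)=0$ for some interior point $p$ of a maximal cone of $\Sigma$, then $(M,\Phi)$ is trivial.
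\end{theorem}
\begin{proof}
Call a maximal cone $\sigma$ \emph{good} if $\beta$ vanishes on $\sigma\times\RR^n$. The cone containing $p$ is good by lemma \ref{lemma-defect} (d) and (e).

We first show that all maximal cones are good. Let $\sigma$ be good and write $\Phi=\varphi_\calB\circ u$ on $\sigma$. Call an interior point $x$ of $\sigma$ \emph{general} if $u_k(x)=u_l(x)$ holds only when $u_k=u_l$. For such a point choose an order $\prec_x$ for which $u(x)$ is decreasing, and let $L_x$ and $\rho_x$ be given by $\calB$ and $\prec_x$. For $x'$ near $x$ the vector $u(x')$ is still decreasing. Hence theorem \ref{thm-retraction} (b) yields
$$u(x')\cdot\rho_x(\Phi(y))=\langle\Phi(x'),\Phi(y)\rangle=g(x',y)=u(x')\cdot u(y)$$
for all $y\in\RR^n$. The two outer terms are linear in $x'$, so they agree for all $x'$, and in particular for $x'=y$. Moreover, $|\rho_x(\Phi(y))|^2=q(y)=|u(y)|^2$ by theorem \ref{thm-retraction} (a). Together this gives $|\rho_x(\Phi(y))-u(y)|^2=0$, i.e.
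\begin{equation} \label{eq-retract}
L_x(\Phi(y)_{\geq t})=u(y)_{\geq t}\quad\text{for all }y\in\RR^n\text{ and }t\in\RR.
\end{equation}
As $\rho_x$ does not increase distances, we get
$$d(\Phi(y),\Phi(y'))^2\geq|u(y)-u(y')|^2=q(y-y')$$
for all $y,y'$. Thus $\beta\leq0$, and $\beta$ vanishes identically by lemma \ref{lemma-defect} (a).

Consequently \eqref{eq-retract} holds for every maximal cone, with its own Chern roots. Taking cardinalities we see that the multiset $\{u_1(y),\ldots,u_r(y)\}$ is independent of the cone for each $y$. Hence so is the multiset of linear forms $\{u_1,\ldots,u_r\}$. We number the bases $\calB_\sigma$ in such a way that $\Phi=\varphi_{\calB_\sigma}\circ u$ on every maximal cone $\sigma$, with one fixed $u$. It remains to check condition \eqref{eq-ranks} of lemma \ref{lemma-splitting} for $f=u$.

Fix a maximal cone $\sigma$ with basis $\calB_\sigma=(b_1,\ldots,b_r)$, and let $j=(\tau,m)$ be any pair. For all $y\in\tau$ we have $H_j\subseteq\Phi(y)_{\geq u_m(y)}$. By \eqref{eq-retract} this implies $L_x(H_j)\subseteq T_j$ for every general $x\in\sigma$. Both sets have $\rk(H_j)$ elements, so
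$$L_x(H_j)=T_j.$$
Now lemma \ref{lemma-leading} (b) gives the inequality ``$\geq$'' in \eqref{eq-ranks}.

For the other inequality consider the function
$$\varepsilon_j(S):=\rk(b_S|H_j)-|S\setminus T_j|$$
on subsets $S\subseteq[r]$. It is submodular. By lemma \ref{lemma-leading} it is non-negative and vanishes on the initial segments of all the orders $\prec_x$. The sets on which a non-negative submodular function vanishes are closed under intersection. General points are dense in $\sigma$, so for each $k$ the set
$$T_{\sigma,k}=\bigcap_{x\in\sigma\text{ general}}\{l \mid u_l(x)\geq u_k(x)\}$$
is an intersection of such initial segments. Fix one of the orders and call it $\prec$. Then every $\varepsilon_j$ vanishes on all initial segments of the ordered set $(T_{\sigma,k},\prec)$. Comparing two consecutive segments we find
$$b_l\in\cl\big(H_j\cup\{b_i \mid i\in T_{\sigma,k},\ i\prec l\}\big)\quad\text{for all }l\in T_{\sigma,k}\cap T_j.$$
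Hence, if we add the elements of $H_{\sigma,k}$ to $\bigcup_{j\in J}H_j$ in the order $\prec$, the rank increases by at most $|T_{\sigma,k}\setminus\bigcup_{j\in J}T_j|$. The inequality ``$\leq$'' in \eqref{eq-ranks} follows by induction on $|J|$.
\end{proof}

\section{Vector bundles on a twisted prism} \label{sec-prism}

In this section we construct fans on which every bundle satisfies the assumptions of theorem \ref{thm-criterion}. Twisted triangular prisms are a classical source of non-projective fans (see \cite{O88} and \cite{E92}). We use a hexagonal one.

\begin{definition}[The fan $\Sigma_3$] \label{def-prism}
Let $e_1,e_2,e_3$ be the standard basis of $\RR^3$, with indices taken modulo $3$. We put
\begin{align*}
A_i&:=4e_i+e_{i+1}, & B_i&:=e_i+e_{i+1},\\
C_i&:=-10e_i-e_{i+2}, & D_i&:=-e_i-2e_{i+2}.
\end{align*}
Let $\Sigma_3$ consist of the following eight cones and their faces:
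\begin{align*}
\sigma_+&:=\cone(A_1,B_1,A_2,B_2,A_3,B_3), & \sigma_i&:=\cone(A_i,B_i,C_i,D_i),\\
\sigma_-&:=\cone(D_1,C_1,D_2,C_2,D_3,C_3), & \tau_i&:=\cone(B_i,A_{i+1},D_{i+1},C_i).
\end{align*}
The generators of $\sigma_i$ and $\tau_i$ satisfy
\begin{gather}
A_i-B_i=3e_i,\qquad D_i-2C_i=19e_i, \label{eq-sigma}\\
P_i:=18B_i-A_{i+1}=C_i-14D_{i+1}=18e_i+14e_{i+1}-e_{i+2}. \label{eq-tau}
\end{gather}
\end{definition}

\begin{lemma} \label{lemma-fan}
$\Sigma_3$ is a complete fan.
\end{lemma}
\begin{proof}
The space $\RR^3$ is tiled by the positive octant, the negative octant and the three wedges $W_i:=\{x \mid x_{i+1}\geq0\geq x_{i+2}\}$. The cone $\sigma_+$ arises from the positive octant by cutting off the three corners $\cone(B_i,e_{i+1},A_{i+1})$. Likewise $\sigma_-$ arises from the negative octant by cutting off the corners $\cone(C_i,-e_i,D_{i+1})$. Moreover,
\begin{equation} \label{eq-inequalities}
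\sigma_i=\{x\in W_i \mid x_{i+1}+10x_{i+2}\leq x_i\leq4x_{i+1}+\tfrac12x_{i+2}\}
\end{equation}
arises from $W_i$ by cutting off $\cone(B_i,-e_i,C_i)$ and $\cone(A_i,e_i,D_i)$.

By \eqref{eq-sigma} and \eqref{eq-tau} the linear relations among the generators of $\sigma_i$ and $\tau_i$ are
$$19A_i+6C_i=19B_i+3D_i\quad\text{and}\quad A_{i+1}+C_i=18B_i+14D_{i+1}.$$
So both are cones over convex quadrangles, whose diagonals are given by the two sides of these equations. The diagonal $\cone(B_i,D_{i+1})$ of $\tau_i$ contains $e_{i+1}=2B_i+D_{i+1}$ and $-e_i=B_i+D_{i+1}$. It therefore divides $\tau_i$ into
\begin{gather*}
\cone(B_i,e_{i+1},A_{i+1})\cup\cone(A_{i+1},e_{i+1},D_{i+1})\quad\text{and}\\
\cone(B_i,-e_i,C_i)\cup\cone(C_i,-e_i,D_{i+1}).
\end{gather*}
Thus $\tau_1,\tau_2,\tau_3$ are made up of exactly the twelve pieces that were cut off, and our eight cones tile $\RR^3$.

In definition \ref{def-prism} the generators of each cone are listed in cyclic order. One reads off that each facet is a facet of exactly two of the cones. These two cones cover a neighbourhood of its relative interior, so no third cone meets this relative interior. Hence any two of the eight cones intersect in a common facet, in a common ray or in the origin.
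\end{proof}

We call a function \emph{piecewise quadratic} on a fan if it agrees with a quadratic form on each maximal cone.

\begin{lemma} \label{lemma-quadratic}
Every piecewise quadratic function on $\Sigma_3$ is a quadratic form. Every function that is linear on each cone of $\Sigma_3$ is linear.
\end{lemma}
\begin{proof}
Let $f$ be given by the form $f_\sigma$ on the maximal cone $\sigma$. We may assume that $f_{\sigma_-}=0$. If two cones share a facet, their forms agree on the whole plane spanned by it. By \eqref{eq-sigma} the vector $e_i$ lies in the planes of both facets $\sigma_i\cap\sigma_\pm$, and by \eqref{eq-tau} the vector $P_i$ lies in the planes of both facets $\tau_i\cap\sigma_\pm$. Hence $f_{\sigma_+}$ vanishes at all $e_i$ and all $P_i$. The first three conditions mean that
$$f_{\sigma_+}=\lambda_1x_2x_3+\lambda_2x_3x_1+\lambda_3x_1x_2,$$
and the other three then read $\lambda_{i+2}=\frac1{18}\lambda_i+\frac1{14}\lambda_{i+1}$. Looking at a coefficient of maximal absolute value we see that $f_{\sigma_+}=0$.

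For two vectors $x,y$ in a common cone write $h(x,y):=\frac12(f(x+y)-f(x)-f(y))$. This is the value of the bilinear form of any maximal cone containing both. The form $f_{\sigma_i}$ vanishes on two distinct planes through $e_i$, so $e_i$ lies in the kernel of its bilinear form. Modulo $e_i$ we have $A_i\equiv B_i$ and $D_i\equiv2C_i$. In the same way $P_i$ lies in the kernel for $f_{\tau_i}$, and modulo $P_i$ we have $A_{i+1}\equiv18B_i$ and $14D_{i+1}\equiv C_i$. Hence
$$14\,h(A_{i+1},D_{i+1})=18\,h(B_i,C_i)=9\,h(A_i,D_i)$$
for all $i$. Going once around the prism shows that all these numbers are zero. The vectors $B_i,C_i$ form a basis of both $\RR^3/\RR e_i$ and $\RR^3/\RR P_i$, and $f(B_i)=f(C_i)=h(B_i,C_i)=0$. Thus $f_{\sigma_i}=f_{\tau_i}=0$.

For the second statement apply the first one to the product of the given function with the coordinate $x_1$.
\end{proof}

To pass to higher dimensions we split one ray into several, as in the wedge construction for simplicial fans (cf.\ \cite{Ew86}):

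\begin{definition}[The fans $\Sigma_n$]
Let $n\geq4$ and $m:=n-2$. We regard $\RR^3$ as the span of the first three standard basis vectors of $\RR^n$. Let $v_1,\ldots,v_{m-1}$ be the remaining standard basis vectors, and let $v_m:=A_1-v_1-\ldots-v_{m-1}$. A pair $(\sigma,J)$ with $\sigma\in\Sigma_3$ and $J\subseteq[m]$ is \emph{admissible} if
$$A_1\in\sigma\iff J=[m].$$
Let $\Sigma_n$ consist of the cones
$$\sigma^J:=\sigma+\cone(v_j \mid j\in J)$$
for all admissible pairs, together with their faces. Note that every cone of $\Sigma_3$ is contained in a cone of $\Sigma_n$.
\end{definition}

\begin{lemma} \label{lemma-wedge}
$\Sigma_n$ is a complete fan, and every piecewise quadratic function on it is a quadratic form.
\end{lemma}
\begin{proof}
Every point of $\RR^n$ can be written uniquely as $x+\sum_jt_jv_j$ with $x\in\RR^3$ and $\min_jt_j=0$. For an admissible pair $(\sigma,J)$, this point lies in $\sigma^J$ if and only if $x\in\sigma$ and $t_j=0$ for all $j\notin J$. In the case $J=[m]$ we use here that $\sum_jv_j=A_1\in\sigma$. Hence the cones cover $\RR^n$, and the intersection of the cones of two admissible pairs $(\sigma,J)$ and $(\tau,I)$ is the cone of the admissible pair $(\sigma\cap\tau,J\cap I)$.

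So we have to show that $\tau^I$ is a face of $\sigma^J$ whenever $\tau\subseteq\sigma$ and $I\subseteq J$. Choose a linear form $\ell$ on $\RR^3$ that is non-negative on $\sigma$ and cuts out the face $\tau$. Extending $\ell$ to $\RR^n$ amounts to choosing numbers $\ell(v_j)$ with sum $\ell(A_1)$. We need them to be zero for $j\in I$ and positive for $j\in J\setminus I$. If $J\neq[m]$, this is possible since one of the numbers is unconstrained. If $J=[m]$, it is possible since $\ell(A_1)\geq0$, with equality exactly for $I=[m]$. The case $(\tau,I)=(\{0\},\emptyset)$ shows that all cones are strongly convex. Thus $\Sigma_n$ is a complete fan. Its maximal cones are the $\sigma^J$ with $\sigma$ maximal and $|J|\geq m-1$.

Let $f$ be piecewise quadratic, and let $h$ and $h_0$ be its bilinear forms on a maximal cone $\sigma^J$ and on $\sigma_1^{[m]}$, respectively. By lemma \ref{lemma-quadratic} the restriction of $f$ to $\RR^3$ is a quadratic form, so $h=h_0$ on $\RR^3\times\RR^3$. For each $j$ the function $x\mapsto f(x+v_j)-f(x)-f(v_j)$ on $\RR^3$ is linear on every cone of $\Sigma_3$, and hence linear by the same lemma. So $h(x,v_j)=h_0(x,v_j)$ for $x\in\RR^3$ and $j\in J$. Finally $h(v_j,v_l)=h_0(v_j,v_l)$ for $j,l\in J$, because both cones contain $v_j$ and $v_l$. As $\RR^3$ and the $v_j$ with $j\in J$ span $\RR^n$, we conclude that $h=h_0$.
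\end{proof}

We can now prove our main result.

\begin{theorem}[Fans with only trivial bundles] \label{thm-main}
For every $n\geq3$, every tropical vector bundle on the complete fan $\Sigma_n$ is trivial.
\end{theorem}
\begin{proof}
Let $(M,\Phi)$ be a bundle on $\Sigma_n$. Its second Chern character is trivial by lemmas \ref{lemma-quadratic} and \ref{lemma-wedge}, so its defect $\beta$ is defined. In the following, the letters (a)--(e) refer to lemma \ref{lemma-defect}. Membership in the cones $\sigma_i$ and in their relative interiors can be checked with \eqref{eq-inequalities}.

The vector $z:=(-2,-2,-2)$ is a positive multiple of the sum of the generators of $\sigma_-$, so it lies in the relative interior of $\sigma_-$. For all $i$ it satisfies
$$A_{i+1}+z=2A_i+C_i.$$
As $A_i$ and $C_i$ lie in a common cone, (a), (b) and (c) give
$$0\leq2\beta(A_i,z)\leq\beta(2A_i+C_i,z)=\beta(A_{i+1}+z,z)\leq\beta(A_{i+1},z).$$
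Applying this three times we get $8\beta(A_i,z)\leq\beta(A_i,z)$. Hence all terms above vanish. The point $2A_i+C_i$ lies in the relative interior of $\sigma_i$. Using (e) in both variables we obtain
$$\beta=0\quad\text{on }\sigma_i\times\sigma_-\text{ for }i=1,2,3.$$

We have $D_1\in\sigma_-$ and $-D_1=(1,0,2)\in\sigma_3$. Hence $\beta(D_1,-D_1)=0$, and $\beta(D_1,\,\cdot\,)$ vanishes identically by (d). The point $y:=(-1,2,1)$ lies in the relative interior of $\sigma_2$, and $D_1+y=(-2,2,-1)$ lies in that of $\sigma_1$. By (c) we have $\beta(D_1+y,y)\leq\beta(D_1,y)=0$. So (a) and (e) give
$$\beta=0\quad\text{on }\sigma_1\times\sigma_2.$$

Finally let $p:=(1,1,-1)$. This point lies in the relative interior of $\sigma_1$, and $-p\in\sigma_2$. Hence $\beta(p,-p)=0$. For $n=3$ the point $p$ is an interior point of the maximal cone $\sigma_1$. For $n\geq4$ it is an interior point of the maximal cone $\sigma_1^{[m]}$: for small $\varepsilon>0$ the equation $p=(p-\varepsilon A_1)+\varepsilon\sum_jv_j$ shows that it is a positive combination of all generators of this cone. The claim now follows from theorem \ref{thm-criterion}.
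\end{proof}

\begin{remark}
The bound $n\geq3$ is optimal. A complete fan of dimension one or two is simplicial and has more rays than its dimension. It therefore carries an integral piecewise linear function $f$ that is not linear, and $\calO(f)$ is non-trivial by remark \ref{remark-invariants}.
\end{remark}

For representable matroids the theorem specializes to a statement on torus-equivariant vector bundles:

\begin{corollary} \label{cor-toric}
Over any field, every toric vector bundle on the complete toric variety of $\Sigma_n$ is a direct sum of trivial line bundles on which the torus acts by characters.
\end{corollary}
\begin{proof}
We use the classification of \cite{K90} in the form given in \cite{P09} and \cite{KM24}. A toric vector bundle is determined by a vector space $V$ with decreasing filtrations $(V_t(x))_{t\in\RR}$ for $x\in\RR^n$. On each maximal cone, $V_t(x)$ is the span of those vectors $b_k$ of a basis for which $u_k(x)\geq t$, where the basis and the integral linear forms $u_k$ may depend on the cone. We have to show that they can be chosen independently of the cone.

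The union of these bases defines a matroid, and the filtrations define a tropical vector bundle with this matroid. By theorem \ref{thm-main} and remark \ref{remark-invariants} there are integral linear forms $u=(u_1,\ldots,u_r)$ with
$$\dim\big(V_s(x)+V_t(y)\big)=|u(x)_{\geq s}\cup u(y)_{\geq t}|\quad\text{for all }x,y,s,t.$$
Choose $x$ such that different forms $u_k$ take different values at $x$. For each form $\chi$ among the $u_k$ put $U:=V_{\chi(x)}(x)$, $U':=V_{-\chi(x)}(-x)$ and $V^\chi:=U\cap U'$. The formula shows that $U+U'=V$ and that $\dim V^\chi$ is the multiplicity of $\chi$. It also shows that $U'\cap V_t(x)=0$ for $t>\chi(x)$. Hence $V=\bigoplus_\chi V^\chi$.

If $\chi(y)\geq t$ and $F:=V_t(y)$, the formula gives $\dim((F+U)\cap(F+U'))=\dim F$, so $V^\chi\subseteq F$. Comparing dimensions we obtain $V_t(y)=\bigoplus_{\chi(y)\geq t}V^\chi$ for all $y$ and $t$, as required.
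\end{proof}

\begin{remark}
Complete toric threefolds without non-trivial toric vector bundles of rank at most three were found in \cite{P09}. The strategy of first showing that Chern classes are trivial comes from there. In \cite{C26} it is carried over to tropical bundles with trivial total Chern class and affinely independent Chern roots, a condition that forces $r\leq n+1$.

Chern roots alone cannot prove theorem \ref{thm-main}, because by \cite{GK12} every complete fan has a non-trivial multivalued conewise linear function. Moreover, the torus action is essential in corollary \ref{cor-toric} for $n=3$: by \cite{PS17} every complete toric threefold carries non-trivial vector bundles if equivariance is not required.
\end{remark}

\end{document}
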